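\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\PK}{P^+_{\mathrm{Ko}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tub}{tub}

\begin{document}
\title{Rational Integrals over Closed Cycles and the Period Torsor}
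\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the algebra of functions on Nori's period torsor can be presented by integrals of rational functions over closed cycles. Once $2\pi i$ is inverted, the only relations needed are linearity, rational substitution and the formula for the volume of $U(2)$. It follows that every natural isomorphism between the de Rham and singular cohomology rings of hypersurface complements is motivic, up to rescaling the grading. On the way we prove that Kontsevich's original algebra of effective periods agrees with the one used by Huber and M\"uller-Stach, which answers a question of theirs.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Fix a subfield $k\subset\C$. Among the oldest examples of periods are the integrals
\[ \int_\gamma \frac{A}{F^m}\,dx_1\wedge\dots\wedge dx_n, \]
where $A,F$ are polynomials over $k$ and $\gamma$ is an $n$-cycle in $\C^n$ avoiding the zeros of $F$. We call $U=\{F\neq0\}\subset\A^n$ a \emph{hypersurface complement}.

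The motivic theory starts from much more general data. The space $P^+$ of \emph{effective formal periods} is generated over $k$ by symbols $(X,Y,\omega,\gamma)$, where $X$ is any variety, $Y$ a closed subvariety, $\omega\in H^n_\dR(X,Y)$ and $\gamma\in H_n(X(\C),Y(\C);\Q)$. The relations are bilinearity, functoriality for maps of pairs, and compatibility with the connecting maps of triples. Products of pairs make $P^+$ an algebra, and $P$ is obtained by inverting the symbol for $2\pi i$. By a theorem of Nori, $\Spec P$ is the torsor of tensor isomorphisms between the de Rham and singular realizations of Nori motives, under the motivic Galois group $G_\mot$. Huber and M\"uller-Stach gave the proof in \cite{HM} for $k=\Q$, and in \cite[Theorem 13.1.4]{book} in general.

Our aim is to show that the rational integrals above already determine this torsor. Singular varieties, relative cohomology and Stokes' formula can all be dropped.

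\begin{defn}\label{defR}
Let $R_n$ be the $k$-vector space generated by symbols $[U,\omega,\gamma]$, where $U\subset\A^n$ is a hypersurface complement, $\omega\in\Omega^n(U)$ and $\gamma\in H_n(U(\C),\Q)$, subject to:
\begin{enumerate}
\item $k$-linearity in $\omega$ and $\Q$-linearity in $\gamma$;
\item $[U',f^*\omega,\gamma']=[U,\omega,f_*\gamma']$ for every morphism $f:U'\to U$.
\end{enumerate}
Products make $R=\bigoplus R_n$ a commutative graded algebra. Let $Q$ be defined in the same way, with $U$ running through all smooth varieties of pure dimension $n$. We put
\[ \lambda=\Bigl[\GL_1,\frac{dx}{x},U(1)\Bigr],\qquad
\kappa=\Bigl[\GL_2,\frac{dx_{11}\wedge dx_{12}\wedge dx_{21}\wedge dx_{22}}{\det(x)^2},U(2)\Bigr], \]
with orientations such that the integrals are $2\pi i$ and $(2\pi i)^3$.
\end{defn}

\begin{thm}\label{main}
\begin{enumerate}
\item There are natural isomorphisms
\[ R[\lambda^{-1}]/(\kappa-\lambda^3)\cong P,\qquad R[\lambda^{-1},\kappa^{-1}]\cong P[u,u^{-1}]. \]
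The second one sends $[U,\omega,\gamma]\in R_n$ to $(U,\emptyset,\omega,\gamma)u^n$.
\item $\Spec R[\lambda^{-1},\kappa^{-1}]$ is a torsor under $(G_\mot\times\Gm)_k$. It is the scheme of all isomorphisms from de Rham to singular cohomology, viewed as functors from hypersurface complements to graded algebras.
\end{enumerate}
The same statements hold for $Q$ and the category of all smooth varieties.
\end{thm}

In particular, $G_\mot\times\Gm$ is the full automorphism group of the singular cohomology ring on either category (Corollary \ref{aut}). It is not enough to invert $\lambda$ alone in part (2), see Remark \ref{sharp}.

The proof passes through the algebra $\PK$ that Kontsevich actually defined in \cite[Definition 20]{Ko}. It uses only smooth varieties, normal crossings divisors and forms of top degree; we recall it in Section \ref{sec2}. Whether it agrees with $P^+$ is left open in \cite[Remarks 1.9 and 2.9]{HM}, and again in \cite[Remark 13.1.8]{book} and \cite[Remark 3.2]{Hu}.

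\begin{thm}\label{kont}
The natural map $\PK\to P^+$ is an isomorphism. Hence \cite[Theorem 6]{Ko} holds with its original definition of periods. Moreover, Stokes' formula may be replaced in that definition by the ideal generated by the single relation $\int_0^1dx=1$.
\end{thm}

The closest earlier result that we know is Ayoub's presentation of $P$ by algebraic functions on polydiscs \cite{Ay1}, see also \cite{CG}. It goes in the opposite direction: it keeps boundaries and Stokes' formula and removes the change of variables. Ayoub \cite{Ay2} also shows that realization functors are determined by smooth varieties, provided one retains the cochain algebras with all their coherences. Theorem \ref{main} needs only the cohomology rings. We use the torsor theorem of \cite{HM,book} as an input. We have not been able to decide two further questions about the torsor, namely whether $P^+\to P$ is injective and whether $\Spec P$ is connected.

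Section \ref{sec1} derives Stokes' formula from the change of variables. Section \ref{sec2} combines this with Nori's basic lemma to prove Theorem \ref{kont}. In Section \ref{sec3} we remove the boundary and then pass to affine space. The first step uses a variant of the iterated deformation to the normal cone (cf.\ \cite{Ro}); Asok, Dubouloz and {\O}stv{\ae}r \cite{ADO} used deformation spaces as smooth models of suspensions. The second step uses Leray's tubes \cite{Le}. Section \ref{sec4} identifies the torsor. Appendix \ref{app} contains the moving lemma on which everything rests. Its general position argument is adapted from Beilinson \cite[Lemma 3.3]{Be}.

\section{Symbols and Stokes' formula}\label{sec1}

Our conventions are as follows.
\begin{itemize}
\item Varieties are reduced, separated and of finite type over $k$. We write $H_*(X,Y)$ for the rational singular homology of the complex points. If $U\subset X$, then $(U,Y)$ stands for $(U,Y\cap U)$.
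\item An \emph{nc pair} $(X,D)$ of dimension $d$ is a smooth variety of pure dimension $d$ with a normal crossings divisor. It is \emph{strict} if the components of $D$ are smooth.
\item A smooth equidimensional variety is \emph{small} if it is affine and its tangent bundle is stably trivial. A \emph{small pair} is a strict pair $(X,D)$ with $X$ small.
\item $\Omega_h^\bullet$ is the $h$-sheafification of the de Rham complex. By \cite{HJ}, it has the usual sections on smooth varieties, $\Omega^p_h(X)=0$ for $p>\dim X$, and it computes de Rham cohomology of pairs.
\end{itemize}
Three standard facts will be used repeatedly.
\begin{itemize}
\item[(E)] If $p:X'\to X$ is proper and an isomorphism over $X\smallsetminus Y$, then $H_*(X',p^{-1}Y)\cong H_*(X,Y)$.
\item[(T)] If $p:X'\to X$ is a proper surjection of smooth varieties of the same pure dimension, then $H_*(X',p^{-1}Y)\to H_*(X,Y)$ is onto for every closed $Y$. Indeed, the trace splits $\Q\to Rp_*\Q$.
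\item[(L)] Let $X\subset\mathbb P^N$ be quasi-projective and let $\mathcal F\in{}^pD^{\geq m}(X)$ be constructible. For a general hyperplane section $L$ we have $H^i(X,L;\mathcal F)=0$ for $i<m$; see \cite[Lemma 3.3]{Be} and \cite[\S5]{dCM}. In particular, if $(X,D)$ is an nc pair of dimension $d$, then $H_i(X,D\cup L)=0$ for $i<d$.
\end{itemize}
General choices can be made over $k$, since $k$ is infinite.

\begin{defn}
Let $K_d$ be the $k$-vector space generated by symbols $[X,D,\omega,\gamma]$, with $(X,D)$ an nc pair of dimension $d$, $\omega\in\Omega^d(X)$ and $\gamma\in H_d(X,D)$. The relations are bilinearity and the \emph{change of variables}
\[ [X',D',f^*\omega,\gamma']=[X,D,\omega,f_*\gamma'] \]
for morphisms $f:(X',D')\to(X,D)$ of such pairs. We write $K_d^\str$, resp.\ $K_d^\circ$, for the space obtained by allowing only strict, resp.\ small, pairs in both generators and relations.
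\end{defn}

Products of pairs make $K=\bigoplus K_d$ a commutative graded algebra, and similarly for the two variants. Let $I=[0,1]$ and
\[ u=[\A^1,\{0,1\},dx,I]\in K_1 . \]
By a \emph{$d$-pair} we mean any pair of varieties $(X,Y)$ with $Y$ closed, $\dim X\leq d$ and $\dim Y<d$. The following is proved in Appendix \ref{app}.

\begin{prop}\label{pairing}
\begin{enumerate}
\item The maps $K^\circ\to K^\str\to K$ are isomorphisms.
\item For all $d$-pairs there are bilinear maps
\[ \langle\ ,\ \rangle:\Omega_h^d(X)\times H_d(X,Y)\to K_d \]
which give back the symbol on nc pairs and satisfy $\langle f^*\omega,\gamma\rangle=\langle\omega,f_*\gamma\rangle$ for every morphism $f$ of $d$-pairs.
\item Let $(X,Y)$ be a $d$-pair and $\gamma\in H_d(X,Y)$. After enlarging $Y$, keeping $\dim Y<d$, the class $\gamma$ is a sum of images of classes on small pairs of dimension $d$.
\end{enumerate}
\end{prop}

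\begin{prop}\label{stokes}
Let $(X,Y)$ be a $d$-pair with $d\geq1$, $\beta\in\Omega_h^{d-1}(X)$ and $\gamma\in H_d(X,Y)$. Then
\[ \langle d\beta,\gamma\rangle=u\,\langle\beta|_Y,\partial\gamma\rangle\qquad\text{in }K_d. \]
\end{prop}

\begin{proof}
Both sides are bilinear and compatible with morphisms of $d$-pairs. In particular we may enlarge $Y$.

We begin with a cylinder. Let $T$ be smooth of dimension $d-1$ and $T'\subset T$ closed of smaller dimension. Suppose that
\[ (X,Y)=(\A^1,\{0,1\})\times(T,T'),\qquad \gamma=I\times\gamma',\qquad\beta=b\,\eta, \]
with $\eta\in\Omega^{d-1}(T)$ and $b\in\Oh(X)$. Let $b_0,b_1\in\Oh(T)$ be the restrictions of $b$ to $x=0$ and $x=1$. As $\eta$ vanishes on $\A^1\times T'$, we have
\begin{equation}\label{cyl}
\langle\beta|_Y,\partial\gamma\rangle=\langle(b_1-b_0)\eta,\gamma'\rangle .
\end{equation}
Put $\ell=(1-x)b_0+xb_1$. Let $Y^+$ be the union of $\A^1\times T'$ and the graphs of $b_0$ and $b_1$. The maps $(b,\pr_T)$ and $(\ell,\pr_T)$ from $(X,Y)$ to $(X,Y^+)$ are linearly homotopic, so they have the same effect on $\gamma$. Pulling back $dx\wedge\eta$ along both gives
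\[ \langle db\wedge\eta,\gamma\rangle=\langle d\ell\wedge\eta,\gamma\rangle
=\langle dx\wedge(b_1-b_0)\eta,I\times\gamma'\rangle=u\,\langle(b_1-b_0)\eta,\gamma'\rangle . \]
The last equality is checked on a resolution of $(T,T')$. This proves the formula for cylinders.

We now reduce the general case to this one. By Proposition \ref{pairing}(3) we may take $X$ smooth affine. Then $\beta$ is a sum of forms $f_0\,df_1\wedge\dots\wedge df_{d-1}$, each of which is pulled back from $\A^d$. So we may assume $X=\A^d$ and $Y=\{F=0\}$ with $F$ non-constant. In general linear coordinates, $F$ is monic up to a scalar in each variable. By linearity in $\beta$ and symmetry in the variables, we may therefore assume that $X=\A^1\times T$ with $T=\A^{d-1}$, that $\beta=b\,\eta$ as above, and that $F$ is monic in the first coordinate.

By (T) we may replace $T$ by a resolution of its normalization in a splitting field of $F$. Now $Y$ is the union of the graphs of distinct functions $a_1,\dots,a_m\in\Oh(T)$. Let $T'$ be the locus where two of them agree, and add $\A^1\times T'$ to $Y$. By (E), the sequence of the triple $(X,Y,\A^1\times T')$ identifies $H_d(X,Y)$ with the kernel of the sum map
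\[ H_{d-1}(T,T')^m\to H_{d-1}(T,T'). \]
Hence $\gamma=\sum_j h_{j*}(I\times\gamma_j')$, where $h_j(x,t)=((1-x)a_1(t)+xa_j(t),t)$. Each $h_j^*\beta$ is again a function times $\eta$, so the first case applies.
\end{proof}

\section{Kontsevich's algebra}\label{sec2}

Let $(X,D)$ be an nc pair of dimension $d$. Let $\tilde D$ be the normalization of $D$ and $\tilde D_1$ the preimage of the singular locus. By (E) there is a boundary map $\partial:H_d(X,D)\to H_{d-1}(\tilde D,\tilde D_1)$.

\begin{defn}[Kontsevich]
$\PK$ is the quotient of the vector space $K$ by the relations
\begin{equation}\label{KS}
[X,D,d\beta,\gamma]=[\tilde D,\tilde D_1,\beta|_{\tilde D},\partial\gamma],\qquad\beta\in\Omega^{d-1}(X).
\end{equation}
\end{defn}

A form of top degree is closed and vanishes on $D$, so it has a class in $H^d_\dR(X,D)$. This defines the natural map $\Theta:\PK\to P^+$. If $(X,D)$ is strict and $X$ affine, every class arises in this way, because $H^*_\dR(X,D)$ is computed by the global sections of $\Omega_X^\bullet(\log D)(-D)$.

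\begin{proof}[Proof of Theorem \ref{kont}]
By Proposition \ref{stokes}, the left side of \eqref{KS} equals $u$ times the right side in $K$. Conversely, let $\xi=[X,D,\omega,\gamma]$. By \eqref{cyl}, relation \eqref{KS} for the form $x\omega$ on $(\A^1,\{0,1\})\times(X,D)$ and the class $I\times\gamma$ reads $u\xi=\xi$. Therefore
\begin{equation}\label{quot}
\PK=K/(u-1)K .
\end{equation}
This is the last assertion of the theorem.

\emph{Surjectivity of $\Theta$.} The space $P^+$ is spanned by the symbols $(X,Y,\omega,\gamma)$ in which $\omega$ has degree $d$ and $(X,Y)$ is an affine $d$-pair; see \cite[Remark 2.9]{HM} and \cite[\S\S9.2, 13.1]{book}. Enlarge $Y$ to $Y'$ as in Proposition \ref{pairing}(3). Since $Y'$ is affine of dimension less than $d$, we have $H^d_\dR(Y',Y)=0$. So $\omega$ lifts to $H^d_\dR(X,Y')$, and our symbol is a sum of symbols of degree $d$ on small pairs of dimension $d$. These lie in the image of $\Theta$.

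\emph{Injectivity of $\Theta$.} We construct a left inverse. Let $S_\bullet(X)$ be the complex of rational singular chains. Let $S'_n(X)$ consist of the $n$-chains $c$ for which there is an $n$-pair $(Z,Z')$ of closed subvarieties of $X$ with $c$ supported on $Z$ and $\partial c$ on $Z'$. This is a subcomplex, functorial in $X$.

For affine $X$ the inclusion $S'_\bullet(X)\subset S_\bullet(X)$ is a quasi-isomorphism. Indeed, Nori's basic lemma \cite[Appendix D]{HM} gives a filtration by closed subvarieties $X_j$ with $\dim X_j\leq j$ and $H_i(X_j,X_{j-1})=0$ for $i\neq j$. We can require $X_n$ to contain a given subvariety of dimension at most $n$. Every class in $H_n(X)$ then comes from $X_n$, and an $n$-cycle on $X_n$ which bounds in $X$ already bounds in $X_{n+1}$.

For $\omega\in\Omega^n_h(X)$ and $c\in S'_n(X)$, the element $\langle\omega|_Z,[c]\rangle$ does not depend on $(Z,Z')$. By Proposition \ref{stokes} and \eqref{quot}, we obtain $k$-linear morphisms of complexes of presheaves
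\[ \Omega_h^\bullet\longrightarrow\Hom_\Q(S'_\bullet,\PK)\longleftarrow\Hom_\Q(S_\bullet,\PK). \]
The second one is a quasi-isomorphism on affine varieties, hence after $h$-sheafification. We sheafify and apply $\Hom(\Z_h(X)/\Z_h(Y),-[n])$ in the derived category of $h$-sheaves. On the left we get $H^n_\dR(X,Y)$. On the right we get singular cohomology, because open covers and proper surjections are of universal cohomological descent \cite[\S5.3]{De}. This yields maps
\[ \varphi:H^n_\dR(X,Y)\to\Hom_\Q(H_n(X,Y),\PK) \]
for all pairs, compatible with morphisms and connecting maps. Hence the rule $(X,Y,\omega,\gamma)\mapsto\varphi(\omega)(\gamma)$ defines a linear map $\Phi:P^+\to\PK$.

Let $(X,D)$ be a small pair and $\omega$ a form of top degree. Both $X$ and $D$ are affine, so $\varphi(\omega)$ is the class of the cocycle $\langle\omega,-\rangle$ on $S'_\bullet(X)/S'_\bullet(D)$. Thus $\Phi\Theta$ fixes $[X,D,\omega,\gamma]$. These symbols span $\PK$ by Proposition \ref{pairing}(1).
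\end{proof}

\begin{cor}
Consider the diagram whose vertices are the $(X,D,i)$ with $(X,D)$ an nc pair, and whose edges are the maps of pairs and the coboundaries $(\tilde D,\tilde D_1,i)\to(X,D,i+1)$. Its diagram category for rational singular cohomology is the category of effective Nori motives.
\end{cor}

\begin{proof}
The map $\Theta$ factors through the period space $P'$ of this diagram. By (T), the Jouanolou--Thomason device \cite[Proposition 4.4]{We} and (L), every class in $H_i(X,D)$ comes from an affine strict pair of dimension $i$. Hence $\PK\to P'$ is onto, and $P'\to P^+$ is bijective. After extension of scalars to $\C$, this is the map between Nori's coalgebras of the two diagrams \cite[Theorem 2.6 and Remark 2.7]{HM}. So the coalgebras agree, and so do their categories of comodules.
\end{proof}

\section{Proof of the presentation}\label{sec3}

Let $Q^\circ$ be defined like $Q$, using small varieties only. We will show that the maps $R\to Q^\circ\to Q\to K$ become isomorphisms when $\lambda$ is inverted.

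\subsection*{Removing the boundary}

A \emph{marking} of a strict pair $(X,D)$ of dimension $d$ is a sequence $\bD=(D_1,\dots,D_r)$ in which each entry is empty or an irreducible component of $D$, and each component occurs. Repetitions are allowed; they are what makes the construction below sufficiently functorial. A \emph{marked map} is a morphism $f:X'\to X$ with $f(D'_i)\subset D_i$ for all $i$, where both pairs have dimension $d$ and both markings have length $r$.

For a component $E$ of $D$, let $z_E$ be the canonical section of $\Oh(E)$ and put $\tau_E=\prod_{D_i=E}t_i$. Let $W=W(X,\bD)$ be the scheme of all $(x,t,s)$ with $x\in X$, $t\in\A^r$ and $s_E$ in the fibre of $\Oh(E)$ at $x$, such that
\[ \tau_Es_E=z_E(x)\ \text{ for all }E,\qquad t_i\neq0\ \text{ if }D_i=\emptyset . \]

\begin{lemma}\label{W}
\begin{enumerate}
\item $W$ is smooth and contains $X\times\Gm^r$ as a dense open subset. If $X$ is small, so is $W$.
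\item For $\omega\in\Omega^d(X)$, the form $\omega_W=\omega\wedge\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_r}{t_r}$ is regular on $W$.
\item For a marked map $f$, the map $f\times\mathrm{id}$ extends to a morphism $W'\to W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point $x$ choose \'etale coordinates $(z_E,w)$, where $E$ runs through the components containing $x$. Over a neighbourhood of $x$, the $t_i$ with $x\notin D_i$ are units, and the $s_E$ with $x\notin E$ can be eliminated. Hence $(t,s_E,w)$ are \'etale coordinates on $W$. This gives smoothness and density. It also gives (2), since $dz_E\equiv\tau_E\,ds_E$ modulo the $dt_i$.

The variety $W$ is affine over $X$. It is cut out transversally, in an open part of the total space of $\Oh^r\oplus\bigoplus\Oh(E)$, by a section of $\bigoplus\Oh(E)$. So $[T_W]=[T_X]+r$ in $K_0(W)$, which completes (1).

For (3), fix $E$ and let $S$ be the set of non-empty $D'_i$ with $D_i=E$. Then $f^*z_E=h\prod_{E'\in S}z_{E'}$ with $h$ regular, and we put
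\begin{equation}\label{lift}
s_E=h\cdot\frac{\prod_{E'\in S}\tau_{E'}}{\tau_E}\cdot\prod_{E'\in S}s_{E'} .
\end{equation}
The fraction is regular on $W'$, because each factor $t_i$ of $\tau_E$ either occurs in the numerator or is a unit.
\end{proof}

Next we close up the chains. Let $\Delta\subset\C$ be the closed unit disc and
\[ N=\{(x,t)\in X(\C)\times\Delta^r\ :\ \text{for each $i$, $|t_i|=1$ or $x\in D_i$}\}. \]
Let $N_D$ be the part over $D$. We embed $N$ into $W(\C)$ by $s_E=\bar\tau_Ez_E(x)$. This embedding commutes with marked maps. That is clear where $\tau_E\neq0$. Where $\tau_E=0$, some $s_{E'}$ in \eqref{lift} vanishes, so both values of $s_E$ are zero. Let $p_i:N\to N$ be the map which replaces $t_i$ by $1$.

\begin{lemma}\label{theta}
For $\gamma\in H_d(X,D)$ there is a unique class $\gamma_W\in H_{d+r}(N)$ which is killed by all $p_{i*}$ and has the same image as $\gamma\times(S^1)^r$ in $H_{d+r}(N,N_D)$.
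\end{lemma}

\begin{proof}
Triangulate $X(\C)$ compatibly with the $D_i$. Give $\Delta$ the cells $e^0=\{1\}$, $e^1$, $e^2$, with $\partial e^2=e^1$ and $\partial e^1=0$. Then $N$ is a subcomplex of $X(\C)\times\Delta^r$. The $p_i$ act on its cellular chains as commuting projectors. Their common kernel $C$ is the direct summand spanned by the cells without a factor $e^0$.

Filter the subcomplex $C_D$ of cells over $D$ by the skeleta of $D$. Each graded piece is a sum of tensor products having the acyclic factor $[e^2\to e^1]$. So $C_D$ is acyclic. Finally, $C/C_D=C_\bullet(X,D)\otimes(e^1)^{\otimes r}$.
\end{proof}

We also write $\gamma_W$ for its image in $H_{d+r}(W)$. By uniqueness, it is compatible with marked maps.

\begin{prop}\label{closed}
The maps $Q^\circ[\lambda^{-1}]\to Q[\lambda^{-1}]\to K[\lambda^{-1}]$ are isomorphisms, and $\kappa=\lambda^3u$ in $K$.
\end{prop}

\begin{proof}
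For a marked strict pair put
\[ \sigma(X,\bD,\omega,\gamma)=\lambda^{-r}[W,\omega_W,\gamma_W]\in Q[\lambda^{-1}]. \]
This is bilinear and satisfies the change of variables for marked maps. Inserting an empty entry into $\bD$ replaces $W$ by $W\times\Gm$ and leaves $\sigma$ unchanged. Here the signs caused by reordering the form and the cycle cancel.

Let $f:(X',D')\to(X,D)$ be any morphism of strict pairs of dimension $d$, with arbitrary markings $\bD'$ and $\bD$ of lengths $r'$ and $r$. For each $j$ choose a component $E_j$ of $D$ containing $f(D'_j)$, taking $E_j=\emptyset$ if $D'_j=\emptyset$. Put $\mathbf E=(E_1,\dots,E_{r'})$. Both arrows in
\[ (X';\bD',\emptyset^{r})\xrightarrow{\ f\ }(X;\mathbf E,\bD)\xleftarrow{\ \mathrm{id}\ }(X;\emptyset^{r'},\bD) \]
are marked maps. Hence $\sigma$ satisfies the change of variables for $f$. Taking $f=\mathrm{id}$ shows that it is independent of the marking. It commutes with multiplication by $\lambda$, so it defines a map $K^\str[\lambda^{-1}]\to Q[\lambda^{-1}]$.

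The marking of length zero shows that $\sigma$ is left inverse to the natural map. In the other direction, let $W_D\subset W$ be the preimage of $D$. By Lemma \ref{theta}, the classes $\gamma_W$ and $\gamma\times(S^1)^r$ agree in $H_{d+r}(W,W_D)$. Proposition \ref{pairing}(2) now gives
\begin{equation}\label{back}
[W,\emptyset,\omega_W,\gamma_W]=\lambda^r[X,D,\omega,\gamma]\qquad\text{in }K=K^\str .
\end{equation}
Thus $Q[\lambda^{-1}]\cong K[\lambda^{-1}]$. By Lemma \ref{W}(1), the same argument works with small varieties throughout. It gives $Q^\circ[\lambda^{-1}]\cong K^\circ[\lambda^{-1}]=K[\lambda^{-1}]$.

Finally take $X=\A^1$, $\bD=(\{0\},\{1\})$, $\omega=dx$ and $\gamma=I$. Then
\[ W=\{t_1s_1-t_2s_2=1\}=\SL_2,\qquad\omega_W=ds_1\wedge dt_1\wedge dt_2/t_2 . \]
The cycle $\gamma_W$ is $I\times S^1\times S^1$, closed up by two solid tori. The homotopy equivalence $(t_1,t_2):\SL_2(\C)\to\C^2\smallsetminus0$ takes it to the boundary of $\Delta^2$. So $\gamma_W=\pm[SU(2)]$. The isomorphism $\Gm\times\SL_2\to\GL_2$ given by $(t,A)\mapsto\mathrm{diag}(t,1)A$ carries $S^1\times SU(2)$ onto $U(2)$. It pulls the form in $\kappa$ back to $\pm\frac{dt}{t}\wedge\omega_W$. Now \eqref{back} gives $\kappa=\pm\lambda^3u$, and the sign is fixed by evaluating the integrals.
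\end{proof}

\subsection*{Passing to affine space}

Let $X$ be small of dimension $d$. A \emph{presentation} $(M,g)$ of $X$ is a closed embedding into a small variety $M$ of dimension $d+c$, together with generators $g_1,\dots,g_c$ of the ideal of $X$. We call it \emph{rational} if $M$ is a hypersurface complement.

Rational presentations exist. Indeed, the conormal module of a closed embedding $X\subset\A^n$ is stably free, so it becomes free after increasing $n$. Lifts of a basis generate the ideal on a principal open neighbourhood of $X$.

Given a presentation, put $M^*=\{g_1\cdots g_c\neq0\}$. Write $\gamma\in H_d(X)$ as $\phi_*\gamma_0$, where $\phi:\Gamma\to X(\C)$ is a map from a finite complex. The map $g:M\to\A^c$ is a submersion along $X$, hence a product near any compact part of $X(\C)$. So $\phi$ extends to a map
\[ \tilde\phi:\Gamma\times\{z\in\C^c:|z_i|\leq\varepsilon\}\to M(\C)\qquad\text{with }g(\tilde\phi(p,z))=z, \]
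uniquely up to homotopy and shrinking $\varepsilon$. The \emph{tube} $\tub\gamma\in H_{d+c}(M^*)$ is the image of $\gamma_0\times\{|z_i|=\varepsilon_i\}$, for any small radii $\varepsilon_i>0$. For $\omega\in\Omega^d(X)$ choose a lift $\tilde\omega\in\Omega^d(M)$ and put
\[ \rho_{M,g}(\omega,\gamma)=\lambda^{-c}\Bigl[M^*,\ \tilde\omega\wedge\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_c}{g_c},\ \tub\gamma\Bigr]. \]

\begin{lemma}\label{tube}
The following hold in $Q^\circ[\lambda^{-1}]$. For rational presentations they hold in $R[\lambda^{-1}]$.
\begin{enumerate}
\item $\rho_{M,g}$ is independent of the lift $\tilde\omega$.
\item Let $(M',g')$ present a variety $X'$ of dimension $d$. If $F:M'\to M$ satisfies $g\circ F=g'$, then $\rho_{M',g'}(F^*\omega,\gamma')=\rho_{M,g}(\omega,F_*\gamma')$.
\item $\rho_{M\times\A^1,(g,y)}=\rho_{M,g}$, where $y$ is the coordinate on $\A^1$.
\item $\rho_{M,g}$ is independent of the generators $g$.
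\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\tilde\omega$ restricts to zero on $X$, then $\tilde\omega\wedge dg_1\wedge\dots\wedge dg_c=\sum g_i\alpha_i$ with $\alpha_i$ regular. The form $g_i\alpha_i/(g_1\cdots g_c)$ is regular on $\{\prod_{j\neq i}g_j\neq0\}$, and there the tube is a boundary.

Parts (2) and (3) follow from the construction. Note that (2) allows us to shrink $M$ around $X$.

(4) Consider first an elementary change, say $g'_1=g_1+ag_2$ and $g'_i=g_i$ for $i>1$. Choose extensions $\tilde\phi$ for the generators $(g_1+\theta ag_2,g_2,\dots,g_c)$, continuously in $\theta\in[0,1]$. Take $\varepsilon_2$ much smaller than $\varepsilon_1$. Then all these tubes avoid both $g_1=0$ and $g'_1=0$. So the two tubes come from one class on $\{g'_1g_1g_2\cdots g_c\neq0\}$. Filling in the second circle shows that this class vanishes on $\{g'_1g_1g_3\cdots g_c\neq0\}$. The difference of the two forms is regular on the latter set, since with $b=a/g_1$ we have
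\[ \Bigl(\frac{dg_1'}{g_1'}-\frac{dg_1}{g_1}\Bigr)\wedge\frac{dg_2}{g_2}=\frac{db\wedge dg_2}{1+bg_2}. \]
Hence elementary changes do not affect $\rho$.

In general $g'=Ag$, and after shrinking $M$ we have $A\in\GL_c(\Oh(M))$. On $M\times\A^c$, the generators $(g,y)$ and $(g,Ay)$ give the same $\rho$ by (2). The matrix $\mathrm{diag}(A,A^{-1})$ takes $(g,Ay)$ to $(g',y)$, and it is a product of elementary matrices by Whitehead's lemma. We conclude by (3).
\end{proof}

\begin{prop}\label{rational}
The map $R[\lambda^{-1}]\to Q^\circ[\lambda^{-1}]$ is an isomorphism.
\end{prop}

\begin{proof}
Let $f:X'\to X$ be a morphism of small varieties of dimension $d$. Choose rational presentations $(M',g')$ and $(M,g)$, with $M\subset\A^n$. We claim that
\begin{equation}\label{rho}
\rho_{M',g'}(f^*\omega,\gamma')=\rho_{M,g}(\omega,f_*\gamma')\qquad\text{in }R[\lambda^{-1}].
\end{equation}
The graph of $f$ embeds $X'$ into $M'\times X$ with stably free conormal module. By Lemma \ref{tube}(3) we may multiply $M'$ by an affine space, so we can assume that this module is free. Its rank is $n'=\dim M'$. Lift a basis to functions $g''_1,\dots,g''_{n'}$ on $M'\times M$. Then $(g,g'')$ presents $X'$ on a principal open neighbourhood $M''\subset M'\times M$. Lemma \ref{tube}(2) and (3), applied to
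\[ (\pr_M,g''):M''\to M\times\A^{n'}, \]
show that this presentation computes the right side of \eqref{rho}.

On the other hand, extend $f$ to $F:M'\to\A^n$. The same graph is presented in $M'\times\A^n$ by $(g',x-F)$. The automorphism $(x',x)\mapsto(x',x-F(x'))$ shows that this presentation computes the left side of \eqref{rho}. Restricting it to $M''$ and applying Lemma \ref{tube}(4) proves the claim.

Taking $f=\mathrm{id}$ shows that $\rho$ is independent of the rational presentation. It commutes with multiplication by $\lambda$, so it defines a map $Q^\circ[\lambda^{-1}]\to R[\lambda^{-1}]$. Presentations with $c=0$ show that it is left inverse to the natural map.

It remains to see that $\rho_{M,g}(\omega,\gamma)=[X,\omega,\gamma]$ in $Q^\circ[\lambda^{-1}]$. As $X$ is affine, there are $v_1,\dots,v_c:X\to\A^n$ with $dg_j(v_i)=\delta_{ij}$. Define $e:X\times\A^c\to\A^n$ by $e(x,y)=x+\sum y_iv_i(x)$. Then $g\circ e\equiv y$ modulo $(y)^2$, so $g\circ e$ presents $X$ on an affine neighbourhood $M_1$ of $X\times0$. Lemma \ref{tube}(2), applied to $e:M_1\to M$ and to $(\pr_X,g\circ e):M_1\to X\times\A^c$, gives
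\[ \rho_{M,g}(\omega,\gamma)=\rho_{X\times\A^c,y}(\omega,\gamma)=[X,\omega,\gamma].\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Propositions \ref{closed} and \ref{rational},
\[ R[\lambda^{-1}]\cong Q[\lambda^{-1}]\cong K[\lambda^{-1}],\qquad \kappa\lambda^{-3}\mapsto u . \]
By \eqref{quot} and Theorem \ref{kont}, the quotient by $u-1$ is $P^+[\lambda^{-1}]=P$. This is the first isomorphism. The second follows because a graded ring $B$ with a unit $u$ of degree $1$ is isomorphic to $(B/(u-1))[u,u^{-1}]$.
\end{proof}

\section{The torsor of ring isomorphisms}\label{sec4}

Let $\Sh$ be the category of hypersurface complements or the category of smooth varieties, with all morphisms. For a commutative $k$-algebra $\Lambda$, let $\Iso_\Sh(\Lambda)$ be the set of families of isomorphisms of graded $\Lambda$-algebras
\[ \varphi_X:H^*_\dR(X)\otimes_k\Lambda\to H^*(X(\C),\Q)\otimes_\Q\Lambda \]
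which are natural in $X\in\Sh$. No compatibility with long exact sequences is required. Together with the torsor theorem for $P$, the next statement gives Theorem \ref{main}(2).

\begin{thm}\label{iso}
The map $\Spec P\times\Gm\to\Iso_\Sh$, which sends $(\psi,a)$ to $a^n\psi$ in degree $n$, is an isomorphism.
\end{thm}

\begin{proof}
Let $A_n$ be generated by symbols $[X,\omega,\gamma]$ with $X\in\Sh$, $\omega\in H^n_\dR(X)$ and $\gamma\in H_n(X)$, modulo bilinearity and functoriality. Cross products make $A=\bigoplus A_n$ a graded algebra. We use the following observation:
\begin{itemize}
\item[$(*)$] every class in $H_n(X)$ comes from an affine $Z\in\Sh$ of pure dimension $n$.
\end{itemize}
For hypersurface complements this follows from (L), by cutting with general hyperplanes. For smooth varieties one first applies \cite[Proposition 4.4]{We}.

By $(*)$, the map from $R$, resp.\ $Q$, to $A$ is surjective. The isomorphism of Theorem \ref{main}(1) factors through $A[\lambda^{-1},\kappa^{-1}]$. Hence
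\[ A[\lambda^{-1},\kappa^{-1}]\cong P[u,u^{-1}]. \]

Linear maps $A\to\Lambda$ are the same as natural families $\varphi_X$ of graded $\Lambda$-linear maps. Such a family consists of algebra homomorphisms if and only if it respects the unit and cross products. We claim that this means exactly that $A\to\Lambda$ is an algebra homomorphism. By the K\"unneth formula, the only point to check is that
\[ [X\times X',\omega\times\omega',\gamma\times\gamma']=0\quad\text{in }A \]
when the total degrees agree but $\deg\gamma\neq\deg\omega$. By symmetry let $\deg\gamma<\deg\omega$. By $(*)$, the class $\gamma$ comes from a variety on which $\omega$ vanishes. This proves the claim.

If all $\varphi_X$ are bijective, then $\lambda$ and $\kappa$ map to units, because $H^1(\GL_1)$ and $H^4(\GL_2)$ have dimension one. Conversely, if $\lambda$ and $\kappa$ map to units, then $\varphi$ comes from a unique point $(\psi,a)$ of $\Spec P\times\Gm$. It is bijective because $\psi$ is an isomorphism of fibre functors.
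\end{proof}

\begin{cor}\label{aut}
The $\Q$-group scheme of automorphisms of the functor $X\mapsto H^*(X(\C),\Q)$ from $\Sh$ to graded algebras is $G_\mot\times\Gm$, where $\Gm$ acts through the grading.
\end{cor}

\begin{proof}
It suffices to check that the natural homomorphism is an isomorphism over $\C$. There, composition with the period isomorphism identifies it with the map of Theorem \ref{iso}.
\end{proof}

\begin{rem}\label{sharp}
The element $\kappa$ is not invertible in $R[\lambda^{-1}]$. For smooth $X$, Deligne's splitting $H^n(X(\C),\C)=\bigoplus_{p,q\leq n}I^{p,q}$ is functorial and compatible with products. Hence projecting $\omega$ to $I^{n,n}$ before integrating defines an algebra homomorphism $R\to\C$. It sends $\lambda$ to $2\pi i$. It sends $\kappa$ to $0$, because $H^4(\GL_2)$ has type $(3,3)$.
\end{rem}

\appendix
\section{Moving chains into small varieties}\label{app}

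We prove Proposition \ref{pairing} by constructing the pairing with values in $K_d^\circ$. All strict pairs in the next three lemmas are quasi-projective of dimension $d$.

\begin{lemma}\label{glue}
The symbol on small pairs extends to a bilinear map $\langle\omega,\gamma\rangle\in K_d^\circ$ on quasi-projective strict pairs $(X,D)$. It is compatible with open immersions and with enlarging the strict divisor $D$.
\end{lemma}

\begin{proof}
Let $(U_i)$ be a finite cover of $X$ by small open subsets. Their intersections are small as well. Call a strict divisor $D^+\supset D$ \emph{adapted} if $H_m(U,D^+)=0$ for all $m<d$ and all intersections $U$ of members of the cover. By (L), the divisor $D+L$ is adapted for general $L$. For adapted $D^+$, the Mayer--Vietoris spectral sequence gives an exact sequence
\begin{equation}\label{MV}
\bigoplus_{i,j}H_d(U_i\cap U_j,D^+)\to\bigoplus_iH_d(U_i,D^+)\to H_d(X,D^+)\to0 .
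\end{equation}
Write the image of $\gamma$ as $\sum\gamma_i$ and put $\langle\omega,\gamma\rangle=\sum[U_i,D^+,\omega,\gamma_i]$. By \eqref{MV} this is independent of the $\gamma_i$.

For sufficiently general $L$, the adapted divisors $D^+\subset D^++L\supset D+L$ give the same value. So the value is independent of $D^+$. Two covers are compared by passing to their union. The compatibilities follow, since a cover of an open subset extends to a cover of $X$.
\end{proof}

\begin{lemma}\label{move}
Let $f:(X_1,D_1)\to(X_2,D_2)$ be proper, with $D_1=f^{-1}D_2$, and finite over $X_2\smallsetminus D_2$. Then $\langle f^*\omega,\gamma\rangle=\langle\omega,f_*\gamma\rangle$.
\end{lemma}

\begin{proof}
Let $j$ be the inclusion of $X_1\smallsetminus D_1$. We first find a dense open subset $v:V\to X_1$ such that
\begin{itemize}
\item[(i)] $V\cap f^{-1}U$ is small for every affine open $U\subset X_2$;
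\item[(ii)] $Rv_*v^*j_!\Q$ vanishes on $D_1$.
\end{itemize}
Choose a very ample $\mathcal L$ on $X_1$ such that $T_{X_1}\otimes\mathcal L$ is globally generated. Let $\Sigma$ be a finite-dimensional space of sections generating $\mathcal L\oplus(T_{X_1}\otimes\mathcal L)^{\oplus d}$. For $s=(s_0,\dots,s_d)\in\Sigma$, let $V_s$ be the locus where $s_0\neq0$ and $s_1\wedge\dots\wedge s_d\neq0$. Its tangent bundle is trivial. It is affine over $X_2$, because $f$ is proper and $\mathcal L$ is ample. So (i) holds.

Locally over $X_1$, the universal open subset in $X_1\times\Sigma$ is carried by a vector bundle automorphism to a product $X_1\times\Sigma^0$. By the K\"unneth formula, the analogue of (ii) holds for it. By generic base change \cite{Fin}, (ii) holds for $V=V_s$ with $s$ general. This $V$ is also dense.

Now consider on $X_2$ the triangle
\[ \mathcal G\to\mathcal F=Rf_*j_!\Q\to\mathcal F_V=Rf_*Rv_*v^*j_!\Q . \]
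By (ii) and proper base change, all three terms vanish on $D_2$. Over $X_2\smallsetminus D_2$ the map $f$ is finite. Moreover, the perverse sheaf $\Q[d]$ on $X_1\smallsetminus D_1$ has no non-zero subobject supported outside $V$. Hence $\mathcal F\in{}^pD^{\geq d}$ and $\mathcal G\in{}^pD^{\geq d+1}$ over $X_2\smallsetminus D_2$. These bounds hold on all of $X_2$, since extension by zero along an affine open immersion is $t$-exact \cite[4.1.3]{BBD}.

Cover $X_2$ by finitely many small $U_i$ and let $L\subset X_2$ be a general hyperplane section. By Bertini's theorem, $D_2+L$ and $D_1^+=D_1+f^{-1}L$ are strict. Let $U$ be any intersection of some of the $U_i$. Proper and generic base change give
\[ H^m(U,L;\mathcal F)=H^m(f^{-1}U,D_1^+),\quad H^m(U,L;\mathcal F_V)=H^m(V\cap f^{-1}U,D_1^+). \]
By (L) for $\mathcal F$, the first group vanishes for $m<d$. By (L) for $\mathcal G$, it injects into the second for $m=d$. Dualizing and applying Mayer--Vietoris, we find that the image of $\gamma$ in $H_d(X_1,D_1^+)$ is a sum of classes coming from the pairs $(V\cap f^{-1}U_i,D_1^+)$. The assertion now follows from Lemma \ref{glue} and the change of variables for the maps of small pairs
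\[ (V\cap f^{-1}U_i,D_1^+)\to(U_i,D_2+L).\qedhere \]
\end{proof}

\begin{lemma}\label{blow}
Let $C\subset X$ be a smooth irreducible closed subvariety of codimension $c>0$ having normal crossings with $D$. Let $\pi:X'\to X$ be its blow-up and $D'=\pi^{-1}(D\cup C)$. If $\gamma'$ is the image of $\gamma\in H_d(X,D)$ in $H_d(X,D\cup C)=H_d(X',D')$, then $\langle\pi^*\omega,\gamma'\rangle=\langle\omega,\gamma\rangle$.
\end{lemma}

\begin{proof}
If $C\subset D$, this is Lemma \ref{move}. Otherwise $C$ is transversal to $D$. Add a general hyperplane section to $D$, and its preimage to $D'$. By (L), the last term of the Gysin sequence
\[ H_d(X\smallsetminus C,D)\to H_d(X,D)\to H_{d-2c}(C,D) \]
then vanishes. So $\gamma$ comes from $X\smallsetminus C$, which is open in both $X$ and $X'$. Now apply Lemma \ref{glue}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pairing}]
A \emph{resolution} of a $d$-pair $(X,Y)$ consists of a closed $Y'\supset Y$ of dimension less than $d$, a quasi-projective strict pair $(X',D')$ of dimension $d$, and a proper map $\pi:X'\to X$ which is an isomorphism over $X\smallsetminus Y'$ and satisfies $D'=\pi^{-1}Y'$. Resolutions exist by the theorems of Chow and Hironaka. Let $\gamma'$ be the image of $\gamma$ in $H_d(X,Y')=H_d(X',D')$. Applying \eqref{MV} to $\gamma'$ proves (3). We put
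\[ \langle\omega,\gamma\rangle=\langle\pi^*\omega,\gamma'\rangle\in K_d^\circ . \]

\emph{Independence of the resolution.} By principalization \cite[Chapter 3]{Kol}, we can enlarge $Y'$ to any given subvariety of dimension less than $d$ through blow-ups of $X'$ as in Lemma \ref{blow}. This does not change the value. Two resolutions with the same $Y'$ are dominated by a third one with that $Y'$, and Lemma \ref{move} applies.

\emph{Functoriality.} Let $f:(X_1,Y_1)\to(X_2,Y_2)$ be a morphism of $d$-pairs. If $f$ is an open immersion, restrict a resolution of the target and use Lemma \ref{glue}. Suppose next that $f$ is proper and an isomorphism outside subvarieties of dimension less than $d$. Then a resolution of the source with $Y'$ large is also a resolution of the target, so the formula holds.

By these two cases we may assume that $X_1$ is irreducible of dimension $d$. Using Nagata's compactification and Chow's lemma, we may also assume that $f$ is proper and $X_1$ is quasi-projective. If $\dim f(X_1)<d$, then $f^*\omega=0$, and $f_*\gamma$ vanishes after enlarging $Y_2$. Otherwise, choose a resolution $(X_2',D_2')$ such that $f$ is finite \'etale over $X_2\smallsetminus Y'_2$. Resolving the closure of the graph in $X_1\times X_2'$ gives a resolution of $X_1$ with $Y_1'=f^{-1}Y_2'$. Its map to $(X_2',D_2')$ satisfies the hypotheses of Lemma \ref{move}. This proves functoriality.

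\emph{Conclusion.} Restricted to nc pairs, or to strict pairs, the pairing defines left inverses of $K^\circ\to K$ and $K^\circ\to K^\str$. Both maps are also surjective. Indeed, by (T) every symbol equals one on a quasi-projective strict pair, and by \eqref{MV} this is a sum of symbols on small pairs. This proves (1) and (2).
\end{proof}

\end{document}
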